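\documentclass[a4paper,12pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\Aloc}{\mathcal{A}_{\mathrm{loc}}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mZ}{\mathcal{Z}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\mY}{\mathcal{Y}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\nuc}{\nu_{\mathrm{c}}}
\newcommand{\diam}{\operatorname{diam}}

\title{The critical decay exponent for the existence of\\ dynamics on quasi-local algebras}
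\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We determine the power-law decay that an interaction on $\Z^D$ needs in order to generate dynamics on the quasi-local algebra of a spin or lattice fermion system. Decay is measured by the usual norm $\|\Phi\|_\nu=\sup_x\sum_{Z\ni x}(1+\diam Z)^\nu\|\Phi(Z)\|$, for which existing results require $\nu\ge D$. We show that the critical exponent is $\nuc=\frac{\sqrt5-1}{2}D$. For $\nu>\nuc$, every interaction with finite norm generates a unique dynamics, which is the limit of the finite-volume dynamics and satisfies a Lieb-Robinson bound. For every $\nu<\nuc$, there is a translation-invariant, time-independent interaction with finite norm that generates no dynamics at all.

The counterexample contains a chain with spatially growing couplings as an encoded subsystem. The existence proof rests on a path expansion for commutators that can be capped at the trivial bound on every length scale.
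\end{abstract}

\section{Introduction}

In this work we study interactions $\sum_Z\Phi(Z)$ of spins or fermions on $\Z^D$ that satisfy
\begin{equation}\label{eq:intro}
\|\Phi\|_\nu:=\sup_{x\in\Z^D}\sum_{Z\ni x}(1+\diam Z)^\nu\,\|\Phi(Z)\|<\infty .
\end{equation}
No restriction is placed on the shape of the sets $Z$ or on the number of their sites. For every $\nu\ge0$, such an interaction defines a derivation on the local observables. We ask for which $\nu$ this derivation is guaranteed to generate a time evolution on the quasi-local algebra $\mA$. The answer is that the threshold lies at the dimension divided by the golden ratio,
\[
\nuc=\frac{\sqrt5-1}{2}\,D\approx0.618\,D .
\]
Above $\nuc$ the dynamics always exists and is unique, see Theorems~\ref{thm:short} and~\ref{thm:all}. Below $\nuc$ it can fail to exist, even for translation-invariant interactions, see Theorem~\ref{thm:no}.

The existence problem goes back to the beginnings of quantum statistical mechanics. Robinson~\cite{R68} solved it for interactions that decay exponentially in the number of sites $|Z|$. The approach through Lieb-Robinson bounds~\cite{LR72,NOS06,NSY19} uses conditions that imply
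\[
\sup_x\sum_{Z\ni x}|Z|\,\|\Phi(Z)\|<\infty ,
\]
and \eqref{eq:intro} guarantees this only for $\nu\ge D$. The bounds designed for the class~\eqref{eq:intro} assume $\nu>D$, see~\cite{MKN17,EMNY20} for spins and~\cite{TW25} for fermions. In one dimension, the criterion of bounded surface energy~\cite{K76}, \cite[Theorem~6.2.6]{BR2} gives $\nu\ge1$. We know of no result that covers the class~\eqref{eq:intro} for any $\nu<D$. In the thermodynamic formalism for slowly decaying interactions, the existence of the dynamics enters as a separate hypothesis~\cite{AM03,JPS26}.

Teufel, Wesle and Wessel~\cite{TWW25} recently relaxed the usual assumptions in another direction. They allow the local terms to grow linearly in space, provided the decay is fast enough for a linear light cone. De~Nittis and G\'omez~\cite{DG26} treat polynomial growth under a different propagation hypothesis. Our counterexample links the two directions: slow decay can produce spatial growth, far beyond linear, inside a homogeneous system.

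Let us explain how this happens and where the golden ratio comes from. Put $a=\nu/D$ and take a cube with $km$ sites. Cut it into $m$ small cubes of $k$ sites, which we call rows. Cut it also into $k$ sparse grids of $m$ sites, which we call columns, such that each row meets each column in one site. Condition~\eqref{eq:intro} allows a term of norm $k^{-a}$ on every row and a term of norm $(km)^{-a}$ on every column. The cube can store one qubit in the code of Shor and Bacon~\cite{S95,B06}. On this code all row terms act as one Pauli matrix, and all column terms act as another. The encoded qubit therefore feels two non-commuting terms of strengths
\[
m\,k^{-a}\qquad\text{and}\qquad k\,(km)^{-a}.
\]
Both are large if $k^a\ll m\ll k^{(1-a)/a}$, and such $m$ exist precisely when $a^2+a<1$. A sequence of growing cubes then forms a chain with exponentially growing couplings, along which a signal reaches infinity in finite time.

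The main task is to show that no other arrangement of terms does better. As in~\cite{MKN17,EMNY20}, we add the terms scale by scale. The usual way to pass to the next scale replaces an evolved operator by a ball containing its support. This forgets that the operator may be very sparse. We instead bound commutators by a sum over chains of terms, in which every link may be replaced by the trivial bound whenever that is smaller (Lemma~\ref{lem:comparison}). The argument is related to the self-avoiding path bounds of Chen and Lucas~\cite{CL21}. The capped sum is then controlled by a concave function of the number of sites occupied in each box (Proposition~\ref{prop:volume}).

Section~\ref{sec:setup} fixes the setting and Section~\ref{sec:results} states the theorems. They are proved in Section~\ref{sec:proofs}, with three elementary lemmas left to Appendix~\ref{app}.

\section{Mathematical setup}\label{sec:setup}

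We equip $\Z^D$, $D\ge1$, with the distance $d$ of the maximum norm and write $X_r:=\{y : d(y,X)\le r\}$. The letters $S,W,X,Y,Z$ denote finite subsets of $\Z^D$.

The algebra $\mA$ is either the CAR algebra over $\ell^2(\Z^D,\C^{n_0})$ with $n_0\ge1$, or the quasi-local algebra of a spin system with local space $\C^{n_0}$ and $n_0\ge2$. We write $\mA_X$ for the subalgebra of observables in $X$, $\Aloc$ for the union of these subalgebras, and $\mA_X^+$ for the even part of $\mA_X$. For spins, all operators count as even. An even operator commutes with every operator of disjoint support. The lattice translations act by automorphisms $T_z$, $z\in\Z^D$.

\begin{definition}
A \emph{time-dependent interaction} on an interval $I\subseteq\R$ is a family of self-adjoint operators $\Phi(Z,t)\in\mA_Z^+$, indexed by non-empty finite sets $Z$ and continuous in $t\in I$. For $\nu>0$ we set
\[
\|\Phi\|_\nu:=\sup_{t\in I}\,\sup_{x\in\Z^D}\sum_{Z\ni x}(1+\diam Z)^\nu\,\|\Phi(Z,t)\| .
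\]
It is \emph{translation-invariant} if $T_z\Phi(Z,t)=\Phi(Z+z,t)$ for all $z$, $Z$ and $t$.
\end{definition}

If $\|\Phi\|_\nu<\infty$ and $A\in\Aloc$, then the series
\[
\mL_{\Phi(t)}A:=\sum_Z[\Phi(Z,t),A]
\]
converges absolutely and uniformly in $t$. In particular, it is continuous in $t$.

\begin{definition}
A \emph{cocycle} on $I$ is a family $(\alpha_{s,t})_{s,t\in I}$ of automorphisms of $\mA$ with $\alpha_{s,t}\alpha_{t,u}=\alpha_{s,u}$. It is \emph{generated by} $\Phi$ if
\[
\partial_t\,\alpha_{s,t}A=\alpha_{s,t}\,\ii\mL_{\Phi(t)}A\qquad\text{for all }A\in\Aloc .
\]
A \emph{weak solution} is a family $(\varphi_t)_{t\in I}$ of linear functionals on $\mA$ with locally bounded norms, such that $\partial_t\varphi_t(A)=\varphi_t(\ii\mL_{\Phi(t)}A)$ for all $A\in\Aloc$.
\end{definition}

For a finite family $\mZ$ of sets, $\alpha^\mZ$ denotes the cocycle generated by the local Hamiltonian $\sum_{Z\in\mZ}\Phi(Z,t)$. If $\mZ$ consists of all subsets of a finite set $\Lambda$, we write $\alpha^\Lambda$. For $\mZ\subseteq\mZ'$ we have Duhamel's formula
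\begin{equation}\label{eq:duhamel}
\alpha^{\mZ'}_{s,t}A-\alpha^{\mZ}_{s,t}A
=\int_s^t\dd u\sum_{Z\in\mZ'\setminus\mZ}\alpha^{\mZ'}_{s,u}\,\ii\bigl[\Phi(Z,u),\alpha^{\mZ}_{u,t}A\bigr].
\end{equation}

\section{Results}\label{sec:results}

Throughout, $\nuc:=\frac{\sqrt5-1}{2}D$. Since $\|\Phi\|_\nu$ increases with $\nu$, it is enough to consider $\nu\le D$. We begin with short times.

\begin{theorem}\label{thm:short}
Let $\nuc<\nu\le D$ and $0<\mu<2\nu-D$. There are constants $c,C>0$, depending only on $D$, $\nu$ and $\mu$, with the following property. Let $0<\|\Phi\|_\nu<\infty$, put $\tau:=c/\|\Phi\|_\nu$, and let $s,t\in I$ with $|t-s|\le\tau$. Then
\[
\alpha_{s,t}A:=\lim_{\Lambda\uparrow\Z^D}\alpha^\Lambda_{s,t}A
\]
exists in norm for all $A\in\mA$, and every weak solution satisfies $\varphi_t=\varphi_s\circ\alpha_{s,t}$. Moreover, for all $A\in\mA_X$ and $r\ge0$ there is an $A'\in\mA_{X_r}$ with $\|A'\|\le\|A\|$ and
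\begin{equation}\label{eq:short}
\|\alpha_{s,t}A-A'\|\le C\,\|A\|\,|X|\,(1+r)^{-\mu}.
\end{equation}
\end{theorem}

The time $\tau$ does not depend on the observable or on the initial time, so the result extends to all of $I$.

\begin{theorem}\label{thm:all}
Let $\nu>\nuc$ and $\|\Phi\|_\nu<\infty$. Then $\Phi$ generates a unique cocycle $(\alpha_{s,t})_{s,t\in I}$. It is the strong limit of $\alpha^\Lambda$ as $\Lambda\uparrow\Z^D$, and every weak solution satisfies $\varphi_t=\varphi_s\circ\alpha_{s,t}$. If $\Phi$ is time-independent, then the closure of $\ii\mL_\Phi$ is the generator of the group $(\alpha_{0,t})_{t\in\R}$.

There are $C,\gamma>0$, depending only on $D$ and $\nu$, such that for all disjoint $X,Y$ and all $A\in\mA_X$, $B\in\mA_Y^+$,
\begin{equation}\label{eq:all}
\bigl\|[\alpha_{s,t}A,B]\bigr\|\le C\,\|A\|\,\|B\|\,|X|\;d(X,Y)^{-\theta},
\qquad\theta:=\e^{-\gamma(1+\|\Phi\|_\nu|t-s|)} .
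\end{equation}
\end{theorem}

The bound~\eqref{eq:all} describes a light cone that opens at most doubly exponentially in time. The next theorem shows that the exponent $\nuc$ cannot be lowered, in any dimension and for any local space.

\begin{theorem}\label{thm:no}
For every $0<\nu<\nuc$ there is a translation-invariant, time-independent interaction $\Phi$ with $\|\Phi\|_\nu<\infty$ that generates no cocycle on any interval of positive length. For fermions, $\Phi$ can be chosen to conserve the particle number.
\end{theorem}

In particular, no extension of $\ii\mL_\Phi$ generates a strongly continuous group of automorphisms. So the failure cannot be repaired by a choice of boundary conditions. It is a many-body effect, since for terms with a bounded number of sites, summability alone is sufficient~\cite{R68}.

The theorems leave the single value $\nu=\nuc$ undecided. We also do not claim that the decay rates in~\eqref{eq:short} and~\eqref{eq:all} are optimal.

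\section{Proofs}\label{sec:proofs}

Sections~\ref{sec:comparison} and~\ref{sec:volume} contain the two main estimates. The three theorems are proved in Sections~\ref{sec:short} to~\ref{sec:no}.

\subsection{A capped path expansion}\label{sec:comparison}

Fix an integer $M\ge2$ and a compact interval $J\subseteq I$. We set
\[
L_n:=M^n,\qquad\rho_n:=L_n^D,\qquad\lambda_Z:=2\int_J\|\Phi(Z,u)\|\,\dd u ,
\]
and sort the non-empty finite sets into the classes
\[
\mC_n:=\{Z : L_{n-1}\le1+\diam Z<L_n\},\qquad n\ge1 .
\]
The unions $\mC_{\le n}$ and $\mC_{>n}$ have the obvious meaning.

Let $G_0(S,Y)$ be $1$ if $S\cap Y\ne\emptyset$ and $0$ otherwise. Given $G_{n-1}$, we define $G_n$ as the smallest non-negative solution of
\begin{equation}\label{eq:G}
G_n=\min\{1,\widetilde G_n\},\qquad
\widetilde G_n(S,Y):=G_{n-1}(S,Y)+\sum_{W\in\mC_n}G_{n-1}(S,W)\,\lambda_W\,G_n(W,Y).
\end{equation}
It is the increasing limit of the iterates $G_n^{(j)}$, obtained by starting from $G_n^{(0)}=0$ and inserting $G_n^{(j)}$ on the right-hand side. Sums and the map $x\mapsto\min\{1,x\}$ preserve monotonicity and subadditivity under unions. Hence $G_n$ is monotone and subadditive in each of its arguments. We write $x$ for the set $\{x\}$.

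\begin{lemma}\label{lem:comparison}
Let $\mZ\subset\mC_{\le n}$ be finite. For all $s,t\in J$, $A\in\mA_S$ and $B\in\mA_Y^+$,
\[
\bigl\|[\alpha^\mZ_{s,t}A,B]\bigr\|\le2\,\|A\|\,\|B\|\,G_n(S,Y).
\]
\end{lemma}

\begin{proof}
Fix $Y$. For an arbitrary finite family $\mZ$ define
\[
c_\mZ(S):=\tfrac12\sup\bigl\|[A,\alpha^{\mZ'}_{s,t}B]\bigr\| ,
\]
where the supremum runs over $\mZ'\subseteq\mZ$, over $s,t\in J$, and over $A\in\mA_S$ and $B\in\mA_Y^+$ of norm at most one. Then $c_\mZ\le1$, and $c_\mZ$ increases with $\mZ$.

Write $\mZ-Z$ for $\mZ\setminus\{Z\}$. By~\eqref{eq:duhamel}, removing the term $Z$ changes $\alpha^{\mZ'}_{s,t}B$ by at most $\lambda_Z\,c_{\mZ-Z}(Z)$ in norm. Removing the elements of a subfamily $\mR\subseteq\mZ$ one after the other gives
\begin{equation}\label{eq:removal}
c_\mZ(S)\le c_{\mZ\setminus\mR}(S)+\sum_{Z\in\mR}\lambda_Z\,c_{\mZ-Z}(Z).
\end{equation}
We claim that for all $n\ge0$, all finite families $\mZ$ and all $S$,
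\begin{equation}\label{eq:Pn}
c_\mZ(S)\le G_n(S,Y)+\sum_{Z\in\mZ\cap\mC_{>n}}G_n(S,Z)\,\lambda_Z\,c_{\mZ-Z}(Z).
\end{equation}
For $\mZ\subset\mC_{\le n}$ this is the lemma, because $\|[\alpha^\mZ_{s,t}A,B]\|=\|[A,\alpha^\mZ_{t,s}B]\|$. Note that~\eqref{eq:Pn} is trivial if $G_n(S,Y)=1$, so we may always assume $G_n(S,Y)<1$.

For $n=0$ we thus have $S\cap Y=\emptyset$. Apply~\eqref{eq:removal} with $\mR$ the family of all sets in $\mZ$ that meet $S$. The remaining terms evolve $B$ into an even operator supported outside $S$. Hence $c_{\mZ\setminus\mR}(S)=0$, and~\eqref{eq:Pn} follows.

Now let $n\ge1$ and assume~\eqref{eq:Pn} for $n-1$. We use a second induction on $|\mZ|$. Put
\[
\mR:=\{Z\in\mZ\cap\mC_{>n} : \widetilde G_n(S,Z)\ge1\},\qquad\mZ':=\mZ\setminus\mR .
\]
Apply~\eqref{eq:Pn} with index $n-1$ to $c_{\mZ'}(S)$. Each $W\in\mZ'\cap\mC_n$ contributes a factor $c_{\mZ'-W}(W)$. To this factor we apply~\eqref{eq:Pn} with index $n$, which is allowed since $|\mZ'-W|<|\mZ|$. Collecting terms and using monotonicity in the family, we obtain
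\[
c_{\mZ'}(S)\le\widetilde G_n(S,Y)+\sum_{Z\in\mZ'\cap\mC_{>n}}\widetilde G_n(S,Z)\,\lambda_Z\,c_{\mZ-Z}(Z).
\]
Every value of $\widetilde G_n$ in this inequality is less than one and therefore equals the value of $G_n$. For $Z\in\mR$ we have $G_n(S,Z)=1$. Inserting the inequality into~\eqref{eq:removal} gives~\eqref{eq:Pn}.
\end{proof}

\subsection{The volume reached on each scale}\label{sec:volume}

The sum $\sum_yG_n(S,y)$ measures the volume that an observable in $S$ can reach by using terms of class at most $n$. We show that it grows only like a small power of $\rho_n$.

\begin{proposition}\label{prop:volume}
Let $a\le1$ and $1-a<p\le\frac{3-\sqrt5}{2}$. There are $M\ge2$ and $\eta>0$, depending only on $D$, $a$ and $p$, such that the following holds. If
\begin{equation}\label{eq:small}
\sum_{Z\in\mC_n,\;Z\ni x}\lambda_Z\le\eta\,\rho_n^{-a}\qquad\text{for all }n\ge1,\ x\in\Z^D,
\end{equation}
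then for all $n\ge0$ and all non-empty $S$,
\begin{equation}\label{eq:volume}
\sum_{y\in\Z^D}G_n(S,y)\,\e^{d(y,S)/L_n}\le2\e\,\rho_n^{\,p}\,|S| .
\end{equation}
\end{proposition}

\begin{proof}
Set
\[
q:=\frac{p}{1-p},\qquad\delta:=\frac{p+a-1}{3},\qquad M:=\lceil4/\delta\rceil .
\]
The upper bound on $p$ says that $p\le(1-p)^2$, that is,
\begin{equation}\label{eq:golden}
q\le1-p=a-3\delta .
\end{equation}
This is where the golden ratio enters. We will use that $\min\{x,y\}\le x^{1-q}y^q$ for $x,y>0$, and that $q(1-p)=p$. Constants $C$ depend only on $D$, $a$ and $p$.

\paragraph{Weights and test families}
Partition $\Z^D$ into the \emph{$n$-boxes} $L_nz+[0,L_n)^D$, $z\in\Z^D$. A function $f\colon\Z^D\to(0,\infty)$ is \emph{$n$-slow} if $f(x)\le\e^{d(x,y)/L_n}f(y)$ for all $x,y$. It is then $m$-slow for all $m\le n$. We write $f(S):=\max_Sf$ and define
\[
V_n(S):=\sum_yG_n(S,y)\,f(y),\qquad
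w_n(S):=\rho_n^{\,p}\sum_{n\text{-boxes }B}|S\cap B|^{1-p}\,f(B).
\]
An $n$-box consists of $\rho_n/\rho_{n-1}$ boxes of the previous scale, so H\"older's inequality gives $w_{n-1}\le w_n$.

For $N\ge1$ and $k\ge1$, an \emph{$(N,k)$-family} is a collection of weights $\xi_Z\ge0$ such that $\sum_{Z\ni x}\xi_Z\le1$ for all $x$, and such that $\xi_Z>0$ only if $\diam Z<L_N$ and $|Z|\ge\rho_N/k$. Given such a family and an $N$-slow $f$, we put
\[
U_n(S):=\sum_Z\xi_Z\,G_n(S,Z)\,f(Z).
\]
Subadditivity in the second argument gives
\begin{equation}\label{eq:UV}
U_n(S)\le\e\,V_n(S).
\end{equation}

We split $\mC_m$ into the subclasses
\[
\mC_{m,\kappa}:=\{W\in\mC_m : \rho_m/\kappa\le|W|<2\rho_m/\kappa\},\qquad\kappa\in\{1,2,4,\dots\}.
\]
At most $C\rho_m^\delta$ of them are non-empty. By~\eqref{eq:small}, the weights $\eta^{-1}\rho_m^a\lambda_W$, restricted to $\mC_{m,\kappa}$, form an $(m,\kappa)$-family. A set $W\in\mC_{m,\kappa}$ meets at most $2^D$ of the $m$-boxes, so for $m$-slow $f$,
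\begin{equation}\label{eq:wW}
w_m(W)\le C\,\rho_m\,\kappa^{p-1}f(W).
\end{equation}

\paragraph{The induction}
We prove the following two statements for all $N$-slow $f$:
\begin{align*}
&(\mathrm V_N)&V_N(S)&\le(2-\rho_N^{-\delta})\,w_N(S)&&\text{for all }S,\\
&(\mathrm U_N)&U_n(x)&\le4\e^2\rho_N^\delta\,k^p\,f(x)&&\text{for all }x\text{, all }n<N\text{ and all }(N,k)\text{-families}.
\end{align*}
Statement $(\mathrm V_n)$ with $f=\e^{d(\cdot,S)/L_n}$ implies~\eqref{eq:volume} for that $n$. Statement $(\mathrm V_0)$ holds with equality. Let $N\ge1$, and assume $(\mathrm V_m)$ for $0\le m<N$ and $(\mathrm U_m)$ for $1\le m<N$. Fix an $N$-slow $f$.

\paragraph{Saturation}
Let $n<N$ and $\diam S<L_N$. We first show that for every $(N,k)$-family,
\begin{equation}\label{eq:sat}
U_n(S)\le C\,\rho_N^\delta\,k\,f(S).
\end{equation}
We have $|S|\le\rho_N$ and $L_n\le L_N/M$. The cap $G_n\le1$ and~\eqref{eq:volume} therefore give
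\[
G_n(S,Z)\le\min\bigl\{1,\;2\e\,\rho_N^2\,\e^{-M d(S,Z)/L_N}\bigr\}\le C\rho_N^\delta\,\e^{-2d(S,Z)/L_N},
\]
where we used $\min\{1,x\}\le x^{\delta/2}$ and $M\delta\ge4$. If $\diam Z<L_N$, it follows that for every $y\in Z$,
\[
G_n(S,Z)\,f(Z)\le C\rho_N^\delta\,f(S)\,\e^{-d(S,y)/L_N}.
\]
We average over $y\in Z$ and use $|Z|\ge\rho_N/k$ to find
\[
U_n(S)\le C\rho_N^\delta\,f(S)\,\frac{k}{\rho_N}\sum_{y\in\Z^D}\e^{-d(S,y)/L_N}.
\]
The last sum is at most $C\rho_N$, which proves~\eqref{eq:sat}.

\paragraph{Proof of $(\mathrm U_N)$}
Fix an $(N,k)$-family and $n<N$. Let $m_0$ be the largest $m\le n$ with $\rho_m\le k$. By~\eqref{eq:UV} and $(\mathrm V_{m_0})$,
\[
U_{m_0}(x)\le2\e^2k^pf(x).
\]
For $m_0<m\le n$, the definition~\eqref{eq:G} gives
\begin{equation}\label{eq:increment}
U_m(x)\le U_{m-1}(x)+\sum_\kappa\sum_{W\in\mC_{m,\kappa}}G_{m-1}(x,W)\,\lambda_W\,U_m(W).
\end{equation}
We have two bounds on $U_m(W)$. One is~\eqref{eq:sat}, and the other follows from~\eqref{eq:UV}, $(\mathrm V_m)$ and~\eqref{eq:wW}. Together they give
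\[
U_m(W)\le C\min\bigl\{\rho_N^\delta k,\;\rho_m\kappa^{p-1}\bigr\}f(W)
\le C\rho_N^\delta\,k^{1-q}\rho_m^{\,q}\,\kappa^{-p}f(W).
\]
Statement $(\mathrm U_m)$, applied to the family given by $\mC_{m,\kappa}$, yields
\[
\sum_{W\in\mC_{m,\kappa}}G_{m-1}(x,W)\,\lambda_W\,f(W)\le C\eta\,\rho_m^{\delta-a}\,\kappa^p\,f(x).
\]
The powers of $\kappa$ cancel, so the double sum in~\eqref{eq:increment} is at most
\[
C\eta\,\rho_N^\delta\,k^{1-q}\rho_m^{\,q-a+2\delta}f(x).
\]
By~\eqref{eq:golden}, the exponent of $\rho_m$ is at most $-\delta$. Summing over all $m$ with $\rho_m>k$, we obtain
\[
U_n(x)\le\bigl(2\e^2k^p+C\eta\,\rho_N^\delta\,k^{1-a+2\delta}\bigr)f(x).
\]
Since $1-a+2\delta<p$, this proves $(\mathrm U_N)$ if $C\eta\le2\e^2$.

\paragraph{Proof of $(\mathrm V_N)$}
Let $S$ be contained in a single $N$-box $B$. We apply~\eqref{eq:sat} to the family given by $\mC_{N,\kappa}$. Alternatively, we can use subadditivity in $S$ and apply $(\mathrm U_N)$ to this family. Taking the better bound and using~\eqref{eq:wW}, we get
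\begin{align*}
\sum_{W\in\mC_{N,\kappa}}G_{N-1}(S,W)\,\lambda_W\,w_N(W)
&\le C\eta\,\rho_N^{1-a+\delta}\,\kappa^{p-1}\min\bigl\{\kappa,\,|S|\kappa^p\bigr\}\,f(B)\\
&\le C\eta\,\rho_N^{1-a+\delta}\,|S|^q\,f(B).
\end{align*}
By~\eqref{eq:golden}, $|S|^q\le|S|^{1-p}$ and $1-a=p-3\delta$. We sum over $\kappa$, and for general $S$ we also sum over the sets $S\cap B$. This gives
\begin{equation}\label{eq:contraction}
\sum_{W\in\mC_N}G_{N-1}(S,W)\,\lambda_W\,w_N(W)\le C\eta\,\rho_N^{-\delta}\,w_N(S)\qquad\text{for all }S.
\end{equation}
Let $V^{(j)}$ be defined like $V_N$, but with the iterate $G_N^{(j)}$. Then $V^{(0)}=0$. If $V^{(j)}\le2w_N$, then $(\mathrm V_{N-1})$, the inequality $w_{N-1}\le w_N$ and~\eqref{eq:contraction} imply
\[
V^{(j+1)}\le\bigl(2-\rho_{N-1}^{-\delta}+2C\eta\,\rho_N^{-\delta}\bigr)w_N\le(2-\rho_N^{-\delta})\,w_N ,
\]
provided that $2C\eta\le M^{D\delta}-1$. Monotone convergence gives $(\mathrm V_N)$. Neither condition on $\eta$ depends on $N$, so the induction is complete.
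\end{proof}

\subsection{Short times: Proof of Theorem~\ref{thm:short}}\label{sec:short}

Put $a:=\nu/D$. The assumption $\nu>\nuc$ means that $1-a<\frac{3-\sqrt5}{2}$. We can therefore choose $p$ as in Proposition~\ref{prop:volume}, and so close to $1-a$ that $\mu<D(a-p)$. Let $M$ and $\eta$ be given by the proposition and set $c:=\eta/(2M^\nu)$. Let $J$ be the closed interval between $s$ and $t$. Then~\eqref{eq:small} holds, because its left-hand side is at most $2\tau\|\Phi\|_\nu L_{n-1}^{-\nu}=\eta\rho_n^{-a}$.

\paragraph{Local approximation}
Let $A\in\mA_X$ and $n\ge1$. We set $r_n:=L_n\ln\rho_n$ and
\[
\mZ_n:=\{Z\in\mC_{\le n} : d(Z,X)\le r_n\},\qquad A_n(u):=\alpha^{\mZ_n}_{u,t}A\in\mA_{X_{r_n+L_n}} .
\]
By Lemma~\ref{lem:comparison}, for all $u\in J$,
\[
\bigl\|[\Phi(Z,u),A_n(u)]\bigr\|\le2\,\|A\|\,\|\Phi(Z,u)\|\sum_{y\in Z}G_n(X,y).
\]
The terms in $\mC_{>n}$ that contain a given site have total norm at most $\|\Phi\|_\nu\,\rho_n^{-a}$. Every other set $Z\notin\mZ_n$ contains only sites $y$ with $\e^{d(y,X)/L_n}\ge\rho_n\ge\rho_n^a$. Applying~\eqref{eq:volume} to both groups gives
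\begin{equation}\label{eq:residual}
\sum_{Z\notin\mZ_n}\bigl\|[\Phi(Z,u),A_n(u)]\bigr\|\le8\e\,\|\Phi\|_\nu\,\|A\|\,|X|\,\rho_n^{\,p-a}=:\varepsilon_n .
\end{equation}
Since $p<\frac12<a$, we have $\varepsilon_n\to0$.

\paragraph{Convergence and locality}
If $\Lambda$ contains $X_{r_n+L_n}$, then~\eqref{eq:duhamel} and~\eqref{eq:residual} give $\|\alpha^\Lambda_{s,t}A-A_n(s)\|\le\tau\varepsilon_n$. Hence $\alpha^\Lambda_{s,t}A$ is a Cauchy net, and its limit satisfies
\begin{equation}\label{eq:approx}
\|\alpha_{s,t}A-A_n(s)\|\le\tau\varepsilon_n .
\end{equation}
By density, the limit exists for all $A\in\mA$.

For~\eqref{eq:short}, take $A':=A_n(s)$ with the largest $n\ge1$ such that $r_n+L_n\le r$. Then $r\le CL_n\ln L_n$, and so $\rho_n^{\,p-a}\le C(1+r)^{-\mu}$. If there is no such $n$, then $r$ is bounded by a constant and we take $A':=0$.

\paragraph{Weak solutions}
The operators $A_n(u)$ lie in a fixed finite-dimensional algebra. For a weak solution $\varphi$, the product rule thus gives
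\[
\partial_u\,\varphi_u\bigl(A_n(u)\bigr)=\sum_{Z\notin\mZ_n}\varphi_u\bigl(\ii[\Phi(Z,u),A_n(u)]\bigr).
\]
Therefore $|\varphi_t(A)-\varphi_s(A_n(s))|\le\tau\varepsilon_n\sup_{u\in J}\|\varphi_u\|$. Letting $n\to\infty$ and using~\eqref{eq:approx}, we find $\varphi_t=\varphi_s\circ\alpha_{s,t}$ on $\Aloc$, and hence on $\mA$. \qed

\subsection{All times: Proof of Theorem~\ref{thm:all}}\label{sec:all}

We may assume $\nu\le D$ and $\Phi\neq0$. Fix $\mu:=(2\nu-D)/2$ and let $\tau$ be as in Theorem~\ref{thm:short}. Given $s,t\in I$, divide the interval between them into $K:=\max\{1,\lceil|t-s|/\tau\rceil\}$ equal pieces.

\paragraph{Existence and uniqueness}
The map $\alpha^\Lambda_{s,t}$ is a product of $K$ isometries, each of which converges strongly. So it converges strongly to a unital $*$-homomorphism $\alpha_{s,t}$. The cocycle identity passes to the limit, and it shows that $\alpha_{t,s}$ is the inverse of $\alpha_{s,t}$. Dominated convergence in the integrated finite-volume equation gives
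\[
\alpha_{s,t}A=A+\int_s^t\dd u\;\alpha_{s,u}\,\ii\mL_{\Phi(u)}A,\qquad A\in\Aloc .
\]
Thus $\alpha_{s,t}$ is strongly continuous in $t$, the integrand is continuous, and $\alpha$ is generated by $\Phi$.

The statement about weak solutions follows by applying Theorem~\ref{thm:short} on each piece. If $\tilde\alpha$ is any cocycle generated by $\Phi$, then $t\mapsto\varphi\circ\tilde\alpha_{s,t}$ is a weak solution for every $\varphi\in\mA^*$. Hence $\tilde\alpha=\alpha$.

\paragraph{The generator}
Let $\Phi$ be time-independent, and let $\varphi\in\mA^*$ vanish on $(1-\ii\mL_\Phi)\Aloc$. Then $\e^t\varphi$ is a weak solution on $\R$. So $\e^t\varphi=\varphi\circ\alpha_{0,t}$ is bounded in $t$, which forces $\varphi=0$. Hence $(1-\ii\mL_\Phi)\Aloc$ is dense, and $\Aloc$ is a core for the generator.

\paragraph{The light cone}
Put $\beta:=\max\{2,(D+1)/\mu\}$ and $R:=(d(X,Y)/2)^{\beta^{-K}}$. We show that the commutator is at most $C\|A\|\|B\||X|/R$, which implies~\eqref{eq:all}. This is trivial if $R<2$. Otherwise set $R_j:=R^{\beta^j}$, so that $R_j\ge2R_{j-1}$ and $R_K<d(X,Y)$.

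We apply the $K$ factors of $\alpha_{s,t}$ in turn. In the $j$-th step we use~\eqref{eq:short} to pass from an operator in $X_{R_{j-1}}$ to one in $X_{R_j}$. The error in this step is at most
\[
C\,\|A\|\,|X|\,(3R_{j-1})^D\,(R_j/2)^{-\mu}\le C'\,\|A\|\,|X|\,R_{j-1}^{-1}.
\]
The errors add up to at most $2C'\|A\||X|/R$, and the final operator commutes with $B$. \qed

\subsection{Non-existence below the threshold: Proof of Theorem~\ref{thm:no}}\label{sec:no}

We realize the chain of cubes described in the introduction. To make the interaction translation-invariant, we store the position of each cube in conserved labels that the terms can read. Storing a program in the state is a familiar device in Hamiltonian models of computation, see for example~\cite{NW08}.

Put $a:=\nu/D$, so that $a<(1-a)/a$. Choose a large integer $\ell$ and an integer $m$ with $\ell^a<m<\ell^{(1-a)/a}$. Then choose $g>1$ such that
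\begin{equation}\label{eq:param}
g^2\,\ell^\nu<m^D\qquad\text{and}\qquad g^2\,(\ell m)^\nu<\ell^D .
\end{equation}
Set $R_s:=(\ell m)^s$ for $s\ge1$. In this section, constants $C$ may depend on $\ell$ and $m$, but not on $s$.

\paragraph{Cells}
For $y\in\Z^D$ let $\hat y:=(11y_1,y_2,\dots,y_D)$. The \emph{cell} $y$ consists of the eleven sites $\hat y,\hat y+e_1,\dots,\hat y+10e_1$. Lemma~\ref{lem:cells} provides, in the cell $0$, projections $\pi^c$ for four labels $c\in\{0,1,\#,\square\}$, and the Pauli operators $\sX,\sZ$ of one qubit. Their translates by $\hat y$ are denoted by $\pi^c_y$, $\sX_y$ and $\sZ_y$. Every translate of $\pi^c$, by any lattice vector, commutes with all translates of all these operators.

\paragraph{Encoded qubits}
The $s$-th \emph{block} is the set of cells
\[
Q_s:=R_se_1+[0,R_s)^D .
\]
Its \emph{rows} are the $m^{sD}$ cubes of side $\ell^s$ into which it is partitioned. Its \emph{columns} are its intersections with the cosets of $\ell^s\Z^D$. Each row meets each column in exactly one cell. For $y\in Q_s$, let $\bar\sZ_{s,y}$ be the product of the operators $\sZ$ over the row through $y$. Let $\bar\sX_{s,y}$ be the product of the operators $\sX$ over the column through $y$.

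Fix the labels of the cells in $Q_s$. Let $|\bar0\rangle$ be the normalized uniform superposition of all qubit configurations in which every row has even parity. Define $|\bar1\rangle$ in the same way with odd parity. A column operator flips the parity of every row. So on the span of $|\bar0\rangle$ and $|\bar1\rangle$, all $\bar\sZ_{s,y}$ act as one Pauli matrix $\bar\sZ_s$, and all $\bar\sX_{s,y}$ act as one Pauli matrix $\bar\sX_s$.

We set $\mY_{2s-1}:=Q_s$ and $\mY_{2s}:=Q_s+2R_se_1$, and define
\begin{align*}
O_{2s-1,y}&:=\bar\sZ_{s,y}&&\text{for }y\in\mY_{2s-1},\\
O_{2s,y}&:=\bar\sX_{s,\,y-2R_se_1}\;\bar\sX_{s+1,\,y+(R_{s+1}-3R_s)e_1}&&\text{for }y\in\mY_{2s}.
\end{align*}
On the encoded qubits, $O_{k,y}$ acts as an operator $O_k$ that does not depend on $y$, namely $O_{2s-1}=\bar\sZ_s$ and $O_{2s}=\bar\sX_s\bar\sX_{s+1}$.

\paragraph{The interaction}
Let $\sigma$ be the labelling of Lemma~\ref{lem:address} and put $j_s:=\lceil C_D\ln R_s\rceil$. For $\ell$ large enough we have $\ell m\ge5$ and $j_s\le\min\{\ell^s,m^s\}$ for all $s\ge1$. For $k\in\{2s-1,2s\}$ and $y\in\mY_k$, define
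\[
\Pi_{k,y}:=\prod_{i=0}^{j_s-1}\pi^{\sigma(y+ie_1)}_{y+ie_1},\qquad
h_k:=\frac{g^k}{R_s^D}\sum_{y\in\mY_k}T_{-\hat y}\bigl(\Pi_{k,y}\,O_{k,y}\bigr).
\]
The projection $\Pi_{k,y}$ tests for the address of $y$. Different $y\in\mY_k$ have different addresses, so the projections $T_{-\hat y}\Pi_{k,y}$ are mutually orthogonal. They commute with all the translated operators $O_{k,y'}$. Hence $h_k$ is self-adjoint, and $\|h_k\|\le g^kR_s^{-D}$.

The row through $y$ lies in $y+(-\ell^s,\ell^s)^D$. The column through $y$ lies in $y+\ell^s\{z\in\Z^D:|z|<m^s\}$. Therefore $h_k$ is supported in a set of sites $W_k$ with
\begin{align*}
|W_{2s-1}|&\le C\ell^{sD},&\diam W_{2s-1}&\le C\ell^s,\\
|W_{2s}|&\le Cm^{sD},&\diam W_{2s}&\le CR_s .
\end{align*}
Let $\Phi(Z)$ be the sum of all $T_zh_k$ with $W_k+z=Z$. This interaction is translation-invariant, and for fermions it conserves the particle number. Each site lies in $|W_k|$ translates of $W_k$. So by~\eqref{eq:param},
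\[
\|\Phi\|_\nu\le\sum_k|W_k|\,(1+\diam W_k)^\nu\,\|h_k\|
\le C\sum_{s\ge1}\left[\Bigl(\frac{g^2\ell^\nu}{m^D}\Bigr)^{s}+\Bigl(\frac{g^2(\ell m)^\nu}{\ell^D}\Bigr)^{s}\right]<\infty .
\]

\paragraph{States that select a finite chain}
For $N\ge1$, let $\sigma^N$ be obtained from $\sigma$ by writing $\square$ on a half-space. This half-space is $\{y_1\ge3R_s\}$ if $N=2s-1$, and $\{y_1\ge5R_s\}$ if $N=2s$. It contains no cell tested by $\Pi_{k,y}$ for $k\le N$, and all cells tested by $\Pi_{k,y}$ for $k>N$.

Let $\omega^N$ be the following product of even states over the blocks and the remaining cells. Every cell $y$ carries the label $\sigma^N(y)$. Every block is in the state $(|\bar0\rangle+|\bar1\rangle)/\sqrt2$. All other qubits are in the state $\sZ=1$. On any finite set, $\omega^N$ is independent of $N$ for large $N$. So $\omega^N$ converges in the weak$^*$ topology as $N\to\infty$.

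Each translate of each $\pi^c$ has expectation $0$ or $1$ in $\omega^N$. For translates that are not aligned with the cells it is $0$, by Lemma~\ref{lem:cells}. For the aligned ones it is determined by $\sigma^N$. By Lemma~\ref{lem:address}, we conclude that
\begin{equation}\label{eq:active}
\omega^N(T_z\Pi_{k,y})=
\begin{cases}1&\text{if }z=0\text{ and }k\le N,\\0&\text{otherwise.}\end{cases}
\end{equation}

\paragraph{Reduction to the finite chain}
Suppose that $\Phi$ generates a cocycle on an interval of positive length. By shifting it in time and concatenating, we obtain automorphisms $(\beta_t)_{t\ge0}$ with $\beta_0=\mathrm{id}$ and $\partial_t\beta_tA=\beta_t\,\ii\mL_\Phi A$ for all $A\in\Aloc$. Put $\omega_t:=\omega^N\circ\beta_t$.

Since $\mL_\Phi T_z\Pi_{k,y}=0$, the identity~\eqref{eq:active} also holds for $\omega_t$. Every term of $\Phi$ is a finite linear combination of operators $h=T_z(\Pi_{k,y}O_{k,y})$, and $h=Ph=hP$ for $P=T_z\Pi_{k,y}$. If $\omega_t(P)=0$, then $\omega_t([h,A])=0$ by the Cauchy--Schwarz inequality. Consequently, for all $A\in\Aloc$,
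\[
\partial_t\,\omega_t(A)=\omega_t\bigl(\ii[H^N,A]\bigr),\qquad
H^N:=\sum_{k=1}^N\frac{g^k}{|\mY_k|}\sum_{y\in\mY_k}\Pi_{k,y}\,O_{k,y}.
\]
The operator $H^N$ is local. On a finite set containing its support, this is a closed linear system of ordinary differential equations. Hence
\[
\omega_t(A)=\omega^N\bigl(\e^{\ii tH^N}A\,\e^{-\ii tH^N}\bigr).
\]
On the encoded qubits with labels $\sigma^N$, the operator $H^N$ acts as $H:=\sum_{k=1}^Ng^kO_k$.

\paragraph{The contradiction}
The operators $O_k$ and $O_{k'}$ anticommute if $|k-k'|=1$ and commute otherwise. Define $\gamma_1:=\bar\sX_1$ and $\gamma_{k+1}:=\ii O_k\gamma_k$. By induction, $\gamma_k$ anticommutes with $O_{k-1}$ and $O_k$ and commutes with all other $O_{k'}$. Therefore, for $1\le k\le N+1$,
\[
\ii[H,\gamma_k]=2g^k\gamma_{k+1}-2g^{k-1}\gamma_{k-1},
\]
where the first term is absent for $k=N+1$ and the second for $k=1$.

The initial state has $\gamma_1=1$. For $k\ge2$, the operator $\gamma_k$ anticommutes with $\gamma_1$, so its initial expectation is zero. Taking $A:=\bar\sX_{1,y}$ for a fixed $y\in Q_1$, we obtain
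\[
\omega^N(\beta_tA)=f_N(t),
\]
with $f_N$ as in Lemma~\ref{lem:jacobi}. The operator $\beta_tA$ is a fixed element of $\mA$, so the left-hand side converges as $N\to\infty$ for every $t\ge0$. By Lemma~\ref{lem:jacobi}, the right-hand side does not. \qed

\appendix

\section{Technical lemmas}\label{app}

The first lemma uses a self-synchronizing code of the type introduced by Gilbert~\cite{G60}.

\begin{lemma}\label{lem:cells}
There are even self-adjoint operators $\pi^0,\pi^1,\pi^\#,\pi^\square,\sX,\sZ$, supported on the sites $0,e_1,\dots,10e_1$, with the following properties.
\begin{enumerate}
\item[(a)] The $\pi^c$ are non-zero, mutually orthogonal projections that commute with $\sX$ and $\sZ$. With $\pi:=\sum_c\pi^c$ one has $\sX^2=\sZ^2=\pi$ and $\sX\sZ=-\sZ\sX$.
\item[(b)] $\pi\,T_{je_1}\pi=0$ for $0<|j|\le10$.
\end{enumerate}
In particular, every translate of $\pi^c$ commutes with all translates of the six operators. For fermions, these operators conserve the particle number.
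\end{lemma}

\begin{proof}
Let $a_j$ be the annihilation operator of the first mode at the site $je_1$. For spins, let it be $|0\rangle\langle1|$ at that site. A binary word of length eleven defines a projection, namely the product of $a_j^*a_j$ over its ones and $a_ja_j^*$ over its zeros. We use the eight words
\[
1110\,u_1u_2u_3\,0,\qquad u_1,u_2,u_3\in\{01,10\}.
\]
The pair $(u_1,u_2)$ encodes the label $c$, and $\pi^c$ is the sum of the two corresponding projections. With
\[
\sX:=\pi\,(a_8^*a_9+a_9^*a_8),\qquad\sZ:=\pi\,(a_9^*a_9-a_8^*a_8),
\]
property~(a) holds. Every word ends in $0$ and contains $111$ only at its beginning. So no proper suffix of one word is a prefix of any of the words, which gives~(b).

Translates with disjoint supports commute because they are even. Distinct overlapping translates have product zero by~(b).
\end{proof}

For fermions with several modes per site, we leave the other modes empty. Each of the eight words has six particles. So cells with fixed labels combine as an ordinary tensor product of qubits, on which $\sX_y$ and $\sZ_y$ are the Pauli matrices.

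\begin{lemma}\label{lem:address}
There are a labelling $\sigma\colon\Z^D\to\{0,1,\#,\square\}$ and a constant $C_D$ with the following property. Let $R\ge2$, $j:=\lceil C_D\ln R\rceil$, $y_1\ge0$ and $|y|\le4R$. Then the word
\[
\sigma(y)\,\sigma(y+e_1)\cdots\sigma(y+(j-1)e_1)
\]
contains no $\square$, and it is not the word read in direction $e_1$ from any other point.
\end{lemma}

\begin{proof}
Choose an injective map $y\mapsto b(y)$ from $\Z^D$ to non-empty binary words, such that the length of $b(y)$ is at most a constant times $\ln(2+|y|)$. Put $\sigma(y):=\square$ for $y_1<0$.

Fill each half-line $\{y_1\ge0\}$ parallel to $e_1$ from left to right. At the first free point $y$, write $\#$ followed by $b(y)$, and repeat. Then each word $\#\,b(y)\,\#$ occurs at most once in the whole labelling. If $C_D$ is large enough, the word in the statement contains such a word.
\end{proof}

The last lemma is an instance of the limit circle phenomenon for Jacobi matrices with rapidly growing entries, see~\cite[Chapter~VII]{B68}. We give a direct proof.

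\begin{lemma}\label{lem:jacobi}
Let $g>1$. Let $B_N$ be the real antisymmetric tridiagonal matrix of size $N+1$ with $(B_N)_{k,k+1}=2g^k$, and put $f_N(t):=(\e^{tB_N})_{11}$. Then there is a $t>0$ for which $f_N(t)$ does not converge as $N\to\infty$.
\end{lemma}

\begin{proof}
Let $\mathsf m_N$ be the spectral measure of $\ii B_N$ in the first basis vector. Then $f_N(t)=\int\cos(Et)\,\dd\mathsf m_N(E)$, and
\[
F_N(t):=\int_0^t(t-u)\,f_N(u)\,\dd u=\int\frac{1-\cos(Et)}{E^2}\,\dd\mathsf m_N(E).
\]
If $N$ is even, the vector $v$ with $v_{2j+1}=g^{-j}$ and $v_{2j}=0$ satisfies $B_Nv=0$. Hence $\mathsf m_N(\{0\})\ge1-g^{-2}$, and $F_N(t)\ge(1-g^{-2})\,t^2/2$.

If $N$ is odd, $B_N$ maps the vector $v$ with $v_{2j}=g^{-j}/2$ and $v_{2j+1}=0$ to the first basis vector. Hence $\int E^{-2}\,\dd\mathsf m_N\le\|v\|^2$, and $F_N(t)\le1/(2(g^2-1))$.

So $F_N(t)$ does not converge if $t$ is large. Since $|f_N|\le1$, dominated convergence shows that $f_N$ cannot converge pointwise.
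\end{proof}

\end{document}
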